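\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem~A}
\newtheorem*{CorB}{Corollary~B}
\newtheorem*{ThmC}{Theorem~C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}
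\title{Symmetries of Poincar\'e maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the endomorphisms of $\PP^k$ whose Poincar\'e map at some repelling periodic point of the small Julia set is invariant under a non-trivial automorphism of $\C^k$. This extends to all dimensions Ritt's theorem on periodic functions with a multiplication theorem.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide, in any dimension, when a Poincar\'e map has a period or any other symmetry. Throughout, $f$ is a holomorphic endomorphism of $\PP^k$ of degree $d\ge2$, and $J$ is the support of its equilibrium measure. Let $p$ be a repelling fixed point of an iterate $f^m$. A \emph{Poincar\'e map} at $p$ is a holomorphic map $\si:\C^k\to\PP^k$, locally invertible at $0$, such that
\[
\si(0)=p \quad\text{and}\quad f^m\circ\si=\si\circ\La~,
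\]
where $\La$ is an automorphism of $\C^k$ with $\La^{-n}\to0$ locally uniformly. Such a map exists, and it is unique up to an automorphism of $\C^k$. A \emph{symmetry} of $\si$ is a holomorphic automorphism $g$ of $\C^k$ with $\si\circ g=\si$.

For $k=1$, Ritt~\cite{Ri} proved in 1922 that $\si$ can be periodic only if $f$ is a power map, a Chebyshev polynomial up to sign, or a Latt\`es map. This has become a basic tool for rigidity questions, see~\cite{EvS,JX1}. For $k\ge2$, Berteloot--Loeb~\cite{BL}, Dinh~\cite{Di} and Dinh--Sibony~\cite{DS1} obtain large groups of affine symmetries from a regularity assumption on the Green current or on $J$, or from a commuting endomorphism. We know of no earlier result describing the consequences of a single symmetry. The map $(x,z)\mapsto(P(x),z^d)$, with $P$ an arbitrary polynomial of degree $d$, shows that $f$ need no longer be critically finite.

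To state the answer, let $\pi:\PP^k\dto Y$ be a dominant rational map with irreducible general fiber and $0\le\dim Y<k$, and suppose that $\pi\circ f=\bar f\circ\pi$ for a rational self-map $\bar f$ of $Y$. An irreducible hypersurface $E\subset\PP^k$ is \emph{horizontal} if it dominates $Y$, and \emph{vertical} otherwise. Write $e(f,E)$ for the ramification index of $f$ along $E$. We call $\pi$ a \emph{parabolic fibration} of $f$ if the horizontal hypersurfaces carry weights $\nu(E)\in\{1,2,\dots,\infty\}$, all but finitely many equal to $1$, such that
\begin{equation}\label{E:nu}
\nu(f(E))=e(f,E)\,\nu(E)~.
\end{equation}

\begin{ThmA}
For an endomorphism $f$ of $\PP^k$ of degree $d\ge2$, the following conditions are equivalent.
\begin{enumerate}
\item The Poincar\'e map at some repelling periodic point in $J$ has a non-trivial symmetry.
\item There is a hypersurface $Z$ such that the Poincar\'e map at every repelling periodic point in $J\setminus Z$ has a non-trivial symmetry.
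\item The map $f$ has a parabolic fibration.
\end{enumerate}
\end{ThmA}

When $Y$ is a point, \eqref{E:nu} says that $f$ is critically finite with parabolic orbifold. For $k=1$ this gives back Ritt's list, see~\cite{Mi}. For $k\ge2$ a repelling point may lie outside $J$, and we make no claim about such points.

We also describe the symmetries. In normal coordinates they are polynomial, and up to finite index they form a lattice in a nilpotent Lie group (Proposition~\ref{P:group}). When $Y$ is a point and $p\notin Z$, they act transitively on the general fibers of $\si$ (Proposition~\ref{P:converse}), so that $f^m$ is a quotient of $\La$ as in the classical examples.

Ji and Xie~\cite{JX1} proved Sullivan's conjecture that a rational function with an infinite linear conformal repeller belongs to Ritt's list. Theorem~A yields a version of this result in all dimensions, with no conformality assumption.

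\begin{CorB}
Let $\Omega\subset\C^k$ be a ball, and $\psi:\Omega\to\PP^k$ an injective holomorphic map whose image meets $J$. Suppose $A_1,A_2$ are invertible affine maps with distinct fixed points, such that $A_i(\overline\Omega)\subset\Omega$ and $f^{n_i}\circ\psi\circ A_i=\psi$ for some $n_i\ge1$. Then $f$ has a parabolic fibration. In particular, $f$ is critically finite or preserves a non-trivial fibration.
\end{CorB}

In the plane the fibered examples can be listed. Let $T_d$ be the Chebyshev polynomial, $T_d(t+t^{-1})=t^d+t^{-d}$.

\begin{ThmC}
An endomorphism $f$ of $\PP^2$ of degree $d\ge 2$ satisfies the conditions of Theorem~A if and only if, after a linear change of coordinates, it is of one of the following types:
\begin{enumerate}
\item $f$ is critically finite with parabolic orbifold;
\item $f=[P(x,y):Q(x,y):z^d]$;
\item $f$ extends a product map $(x,z)\mapsto(P(x),\pm T_d(z))$;
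\item $f$ preserves a pencil $\{x^ay^b/z^{a+b}=\mathrm{cst}\}$ with $a,b\ge1$ coprime.
\end{enumerate}
\end{ThmC}

Normal forms for the maps of type~(4) are given in~\cite{DJ,FP}.

\medskip

The paper is organized as follows. Section~\ref{S:group} describes the group of symmetries. In Section~\ref{S:fields} we show that a non-trivial symmetry produces a finite-dimensional space of local vector fields, and that this space is defined by algebraic differential equations. The second step uses Siegel's method of auxiliary polynomials. It plays the role of the algebraization of local symmetries of Julia sets in~\cite{DFG,JX2}. In Section~\ref{S:fib} we construct the fibration and prove the converse, and we then deduce the three statements above.

\section{The group of symmetries}\label{S:group}

\subsection{The Green current}

We refer to~\cite[\S1]{DS2} for the following facts. Let $F$ be a homogeneous lift of $f$ to $\C^{k+1}$. The function $G=\lim d^{-n}\log\|F^n\|$ is continuous and plurisubharmonic outside the origin, $G\circ F=dG$, and $G-\log\|\cdot\|$ is bounded. It is a potential of the Green current $T$, which satisfies $f^*T=dT$. If $\om$ is the Fubini--Study form, the forms $d^{-n}(f^n)^*\om$ have uniformly bounded local potentials. The equilibrium measure $\mu=T^k$ gives no mass to proper local analytic sets, and $f^{-1}(J)=J$. We need two further results, see~\cite{BD} and~\cite[\S1.4]{DS2}.
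\begin{itemize}
\item[(P1)] The repelling periodic points lying in $J$ are dense in $J$.
\item[(P2)] If $a$ is not a critical value of any iterate, then $d^{-kn}(f^n)^*\delta_a\to\mu$. Moreover, for each $\varepsilon>0$ there is a ball centered at $a$ on which every $f^n$ has at least $(1-\varepsilon)d^{kn}$ inverse branches, whose images have diameters tending uniformly to $0$ as $n\to\infty$.
\end{itemize}

The next lemma rests on a classical lifting argument, compare~\cite{Ue}.

\begin{lemma}\label{L:equi}
Let $\psi_0$ be a holomorphic map from a ball $\Omega$ to $\PP^k$. The holomorphic maps $\psi:\Omega\to\PP^k$ with $\psi^*T=\psi_0^*T$ are uniformly Lipschitz on compact subsets of $\Omega$.
\end{lemma}

\begin{proof}
Choose lifts $\hat\psi,\hat\psi_0$ to $\C^{k+1}\setminus\{0\}$. Since $G\circ\hat\psi-G\circ\hat\psi_0$ is pluriharmonic, we can make it vanish by multiplying $\hat\psi$ by a unit. Then $\|\hat\psi\|$ is uniformly comparable to $\|\hat\psi_0\|$, and Cauchy's estimates apply.
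\end{proof}

\subsection{Normal forms}

Fix a Poincar\'e map $\si$. By the Poincar\'e--Dulac theorem we may assume that $\La$ is a polynomial automorphism whose $i$-th component contains only monomials $z^\alpha$ with $\lambda^\alpha=\lambda_i$, where $\lambda_1,\dots,\lambda_k$ are the eigenvalues at $0$. Give $z_i$ the weight $w_i=\log|\lambda_i|>0$.

Let $\cS$ be the set of polynomial maps with non-zero Jacobian whose $i$-th component has weighted degree at most $w_i$ for each $i$. These are the sub-resonant maps of~\cite{GK}, with constant terms allowed. They are block triangular with linear diagonal blocks, so they form a group of automorphisms of $\C^k$. It is a linear algebraic group, acting faithfully on the space $\cP$ of polynomials of weighted degree at most $\max w_i$. Taking top-degree parts defines a homomorphism $\rho$ from $\cS$ onto the subgroup $\cL$ of weighted homogeneous maps. Its kernel $\cU$ is unipotent, and $\cS=\cU\rtimes\cL$.

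Write $\La=\delta\ell$, where $\delta=\mathrm{diag}(|\lambda_i|)$ is central in $\cL$. The eigenvalues of $\ell$ on $\cP$ have modulus $1$, so the coefficients of $\ell^{\pm n}$ grow at most polynomially. For a germ of holomorphic map $g$ at $0$, not necessarily fixing $0$, we set
\[
g_n=\La^{-n}g\La^n=\ell^{-n}(\delta^{-n}g\,\delta^n)\ell^n~.
\]
If $g\in\cS$, then $\delta^{-n}g\,\delta^n$ tends to $\rho(g)$ exponentially fast. Hence there is $\theta_0<1$ such that, uniformly for $g$ in compact subsets of $\cS$,
\begin{equation}\label{E:contract}
g_n-\rho(g_n)=O(\theta_0^n)\quad\text{in }\mathrm{End}(\cP)~.
\end{equation}

\begin{lemma}\label{L:poly}
Let $g$ be a germ at $0$ whose Jacobian does not vanish identically. If for large $n$ the germs $g_n$ extend to a fixed ball centered at $0$ and are uniformly bounded there, then $g\in\cS$.
\end{lemma}

\begin{proof}
Each Taylor coefficient of $\delta^{-n}g\,\delta^n=\ell^ng_n\ell^{-n}$ grows at most polynomially in $n$. The coefficient of $z^\alpha$ in the $i$-th component is $e^{n(\langle w,\alpha\rangle-w_i)}$ times that of $g$. It must therefore vanish when $\langle w,\alpha\rangle>w_i$.
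\end{proof}

\subsection{Structure of the group}

Let $\Ga$ be the group of symmetries of $\si$. The functional equation gives $\La\Ga\La^{-1}\subset\Ga$. Since $\si$ is injective near $0$, only the identity of $\Ga$ fixes $0$, and the points $g(0)$ with $g\in\Ga$ are isolated points of the analytic set $\si^{-1}(p)$. If $g\neq\id$, then the points $\La^ng\La^{-n}(0)=\La^n(g(0))$ are pairwise distinct. Thus $\Ga$ is trivial or infinite.

We use two theorems on discrete groups. By Mal'cev's theorem, a discrete subgroup of a simply connected nilpotent Lie group is cocompact in the smallest closed connected subgroup containing it~\cite[Chapter~II]{Ra}. By Auslander's theorem, if $R$ is a closed connected solvable normal subgroup of a Lie group $H$, then the closure of the image in $H/R$ of a discrete subgroup of $H$ has solvable identity component~\cite[Theorem~8.24]{Ra}.

\begin{prop}\label{P:group}
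The group $\Ga$ is a discrete subgroup of $\cS$. The subgroup $\Ga_1=\Ga\cap\cU$ has finite index in $\Ga$, and is cocompact in a closed connected real subgroup $N\subset\cU$ normalized by $\La$. In particular $\dim N>0$ if $\Ga$ is non-trivial.
\end{prop}

\begin{proof}
Let $\cA\supset\Ga$ be the group of automorphisms of $\C^k$ preserving $\si^*T$. It is normalized by $\La$. By Lemma~\ref{L:equi} the maps $\si\circ g$ with $g\in\cA$ are equicontinuous at $0$. Composing with the local inverse of $\si$, we see that the elements of $\cA$ for which $g(0)$ is small enough are uniformly bounded on a fixed ball. For any $g\in\cA$ we have $g_n(0)\to0$, so Lemma~\ref{L:poly} gives $\cA\subset\cS$. This subgroup is closed, because $T$ has continuous potentials. The same bound shows that $K=\cA\cap\cL$ is compact. The remarks preceding the proposition show that $\Ga$ is discrete.

For $g\in\cA$ the sequence $\rho(g_n)=\ell^{-n}\rho(g)\ell^n$ is bounded. Conjugation by $\ell$ on $\mathrm{End}(\cP)$ has only eigenvalues of modulus $1$, so a bounded orbit is recurrent. By~\eqref{E:contract}, a subsequence of $(g_n)$ converges to $\rho(g)$, whence $\rho(g)\in K$. Therefore $\Ga\subset\cU\rtimes K$. By Auslander's theorem, the identity component $S$ of the closure of $\rho(\Ga)$ is a compact torus. The group $\Ga_0=\Ga\cap\rho^{-1}(S)$ has finite index in $\Ga$. Now $\La$ normalizes $S$ and permutes its finitely many weights on $\cP$, so some power $\La^j$ with $j\ge1$ centralizes $S$.

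Let $N$ be the smallest closed connected subgroup of $\cU$ containing $\Ga_1$, and write $N=\Ga_1N_0$ with $N_0$ compact. We have $\La N\La^{-1}\subset N$, with equality for reasons of dimension. Take $g\in\Ga_0$. The elements $\La^jg\La^{-j}$ and $g$ of $\Ga$ have the same image under $\rho$, so $\La^jg\La^{-j}\in Ng$. It follows that $g_{nj}\in Ng$ for all $n$, and in the limit $\rho(g)\in Ng$. Thus $g(0)\in N(0)$. Every coset $\Ga_1g$ in $\Ga_0$ then contains an element sending $0$ into the compact set $N_0(0)$. This set contains only finitely many isolated points of $\si^{-1}(p)$, so there are finitely many cosets.
\end{proof}

\section{Invariant vector fields}\label{S:fields}

\subsection{Limits of deck maps}

A \emph{deck map of level $n$} on an open set $U\subset\PP^k$ is a holomorphic map $\ga:U\to\PP^k$ with $f^n\circ\ga=f^n$. It is also a deck map of every higher level, and it satisfies $\ga^*T=T$. If $U$ is connected, $\ga$ is determined by its value at one point whose image is a regular value of $f^n$. So $U$ carries at most $d^{kn}$ deck maps of level $n$.

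Fix $0<\theta<1$. For $x\in\PP^k$, let $\fv_x$ be the set of germs of holomorphic vector fields $v$ at $x$ with the following property. There exist a neighborhood $U$ of $x$, a constant $C$, and holomorphic maps $\phi_t:U\to\PP^k$ depending smoothly on a small real parameter $t$, such that $\phi_0=\id$, $\partial_t\phi_t|_{t=0}=v$, and for all $t$ and $n$ the map $\phi_t$ is at uniform distance at most $C\theta^n$ from a deck map of level $n$ on $U$. Increasing $C$, it is enough to check this for large $n$.

\begin{lemma}\label{L:dim}
The set $\fv_x$ is a real vector space of dimension at most $k\log d/|\log\theta|$. If $x$ is not critical, then $f_*\fv_x=\fv_{f(x)}$.
\end{lemma}

\begin{proof}
A composition of deck maps of level $n$ is again one. So if $\phi^1,\dots,\phi^s$ are families as above, with derivatives $v_1,\dots,v_s$, then for small $t\in\R^s$ the map $\Phi_t=\phi^1_{t_1}\circ\dots\circ\phi^s_{t_s}$ is within $O(\theta^n)$ of a deck map of level $n$ on a small ball around $x$. Restricting $t$ to lines shows that $\fv_x$ is a vector space.

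Suppose the $v_i$ are independent over $\R$. Evaluation of $\Phi_t$ at a suitable finite set of points is an immersion at $t=0$, so the distance between $\Phi_t$ and $\Phi_{t'}$ is at least $c|t-t'|$. A grid of parameters whose mesh is a large multiple of $\theta^n$ therefore yields at least $c'\theta^{-sn}$ distinct deck maps of level $n$. Hence $\theta^{-s}\le d^k$.

Finally, conjugation by the local biholomorphism $f$ identifies the deck maps of level $n$ close to the identity near $x$ with those of level $n-1$ close to the identity near $f(x)$.
\end{proof}

\begin{prop}\label{P:local}
Suppose the Poincar\'e map at a repelling periodic point $p\in J$ has a non-trivial symmetry. Then there exist a ball $U$ in an affine chart, meeting $J$, and a non-zero finite-dimensional complex vector space $W$ of holomorphic vector fields on $U$, such that:
\begin{itemize}
\item[$(*)$] if $y\in U\cap J$ is not critical for $f^n$ and $f^n(y)\in U$, then $f^n$ maps the germ of $W$ at $y$ onto the germ of $W$ at $f^n(y)$.
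\end{itemize}
\end{prop}

\begin{proof}
Keep the notation of Proposition~\ref{P:group} and its proof. For every $n$,
\[
N=(\La^{-n}\Ga_1\La^n)(\La^{-n}N_0\La^n)~,
\]
and by~\eqref{E:contract} the second factor lies within $O(\theta_0^n)$ of the identity. Each $u\in\La^{-n}\Ga_1\La^n$ satisfies $f^{mn}\circ\si\circ u=f^{mn}\circ\si$, so $\si u\si^{-1}$ is a deck map of level $mn$ near $p$. Take $\theta=\theta_0^{1/m}$. Any non-trivial one-parameter subgroup of $N$ then gives a non-zero element of $\fv_p$.

Choose $x\in J$ for which $\dim\fv_x$ is maximal, and a small ball $U$ around $x$ on which the families defining a basis of $\fv_x$ all exist. For $y\in U$, the germs at $y$ of this basis are independent elements of $\fv_y$. When $y\in J$ they span $\fv_y$, by maximality. Let $W$ be their complex span. Property $(*)$ follows from Lemma~\ref{L:dim}.
\end{proof}

\subsection{Algebraicity}

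A \emph{local system of vector fields} on an open set is a locally constant subsheaf of finite-dimensional complex vector spaces of the sheaf of holomorphic vector fields.

\begin{prop}\label{P:global}
Let $U$ and $W$ be as in Proposition~\ref{P:local}. There exist a hypersurface $Z$ and a non-zero local system of vector fields $\cW$ on $\PP^k\setminus Z$ such that $f^*\cW=\cW$ on a dense Zariski open set, and such that the values of the sections of $\cW$ form an algebraic subbundle $\cD$ of the tangent bundle of $\PP^k\setminus Z$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_k$ be the affine coordinates and $v_1,\dots,v_w$ a basis of $W$. Consider the operators $\tau:v\mapsto\partial^\alpha(v(x_i))$. We can choose $\tau_1,\dots,\tau_w$ among them so that $s^0=\det(\tau_iv_j)$ does not vanish identically. Fix an integer $o$ greater than their orders. Let $s=(s^0,s^1,\dots)$ be the vector of all maximal minors of the matrix $(\tau v_j)$, where $\tau$ runs over the operators of order at most $o$. In other words, $s$ is the exterior product of the $o$-jets of the $v_j$.

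\begin{lemma}\label{L:alg}
The quotients $s^i/s^0$ are algebraic over $\C(x_1,\dots,x_k)$.
\end{lemma}

We postpone the proof. By the lemma and Cramer's rule, there are matrices $A,A_1,\dots,A_k$ of algebraic functions such that, for every $v\in W$, the vector $\xi=(\tau_1v,\dots,\tau_wv)$ satisfies
\[
\partial\xi/\partial x_i=A_i\xi\quad\text{and}\quad v=A\xi~.
\]
These vectors $\xi$ form a space of dimension $w$, so they are all the solutions of the differential system. Let $Z$ be a hypersurface, containing the hyperplane at infinity, outside which all branches of these matrices are holomorphic. The elements of $W$ can be continued analytically along every path in $\PP^k\setminus Z$, and a loop that fixes the matrices preserves $W$. So $W$ has only finitely many determinations. Their sum is a local system $\cW$. Its values span the sum of the images of the branches of $A$. This sum is algebraic and single-valued, hence is an algebraic subbundle once $Z$ is enlarged.

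By (P2) and $(*)$, for every large $n$ the local system $(f^n)^*\cW$ contains $W$ on some non-empty open subset of $U$. It is defined on a dense Zariski open set, so it contains all the determinations of $W$ there. Comparing ranks gives $(f^n)^*\cW=\cW$. Applying this to $n$ and $n+1$, we get $f^*\cW=\cW$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:alg}]
Suppose $\varphi=s^i/s^0$ is transcendental. Pick $a\in U\cap J$ which is not a critical value of any iterate and satisfies $s^0(a)\neq0$. Take balls $B_0\Subset B_1\Subset B_2\Subset U$ centered at $a$, such that $s^0$ has no zero on $\overline{B_2}$. By (P2), there are $c>0$ and a ball $B$ centered at $a$, with $2B\subset B_0$, such that for large $n$ the map $f^n$ has at least $c\,d^{kn}$ inverse branches $h:2B\to B_0$. Their images are pairwise disjoint. Since $h(a)\in J$, each of them preserves $W$ by $(*)$. Below, $C$ and $c$ denote positive constants depending only on the data fixed so far.

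\smallskip
\noindent{\bf 1.} We first estimate the image of $s$ under $f^n$. Write $X=(X_0,\dots,X_k)=F^n(1,x)$, and let $\Jac(f^n)$ be the Jacobian in the affine chart. The function $\Delta_n=X_0^{k+2}\Jac(f^n)$ is a universal polynomial in $X$ and its first derivatives, and is divisible by $X_0$. Where $\Delta_n\ne0$, the map $f^n$ acts linearly on $o$-jets of vector fields. Let $L_n$ be the $w$-th exterior power of this action. By the chain rule, there is an integer $b$ independent of $n$ such that the entries of $\Delta_n^bL_n^{\pm1}$ are universal polynomials in $X$ and its derivatives. Thus $s_n=\Delta_n^bL_ns$ is holomorphic on $U$. We have $\bigl|\log\|X\|\bigr|\le Cd^n$ near $\overline{B_2}$, so Cauchy's estimates give
\begin{equation}\label{E:upper}
\|X\|+\|s_n\|\le e^{Cd^n}\quad\text{on }B_2~.
\end{equation}

On $h(B)$ the map $f^n$ takes its values in $B$, so $|X_0|\ge c\|X\|$. Also $|\Jac(f^n)|\ge c$ there, by Cauchy's estimates for $h$. Hence $|\Delta_n|\ge e^{-Cd^n}$ and $\|L_n^{-1}\|\le e^{Cd^n}$ on $h(B)$, which gives $\|s_n\|\ge e^{-Cd^n}$. Since $h$ preserves $W$, the vector $s_n$ is proportional to $s\circ f^n$ on $h(B)$. Therefore
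\begin{equation}\label{E:lower}
s_n^i/s_n^0=\varphi\circ f^n\quad\text{and}\quad|X_0s_n^0|\ge e^{-Cd^n}\quad\text{on }h(B)~.
\end{equation}

\smallskip
\noindent{\bf 2.} Let $\kappa$ be a large integer. Counting coefficients, we find a non-zero polynomial $Q$ of degree at most $\kappa$ in $k+1$ variables such that $q(x)=Q(x,\varphi(x))$ vanishes at $a$ to an order $M\ge c\,\kappa^{1+1/k}$. As $\varphi$ is transcendental, $q(x^*)\neq0$ for some $x^*\in B$. The function
\[
q_n=(X_0s_n^0)^\kappa\,Q(f^n,s_n^i/s_n^0)
\]
is holomorphic on $U$. By~\eqref{E:upper} and~\eqref{E:lower},
\[
\sup_{B_2}\log|q_n|\le C\kappa d^n+O(1)\quad\text{and}\quad\log|q_n(h(x^*))|\ge-C\kappa d^n-O(1)~,
\]
where the terms $O(1)$ depend on $Q$ but not on $n$. Since $h(x^*)\in B_0$, Jensen's inequality shows that the zero divisor $H_n$ of $q_n$ has mass at most $C\kappa d^n+O(1)$ in $B_1$. The Chern--Levine--Nirenberg inequality then yields
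\[
\int_{B_0}[H_n]\wedge\bigl((f^n)^*\om\bigr)^{k-1}\le C\kappa\,d^{kn}+O(d^{(k-1)n})~.
\]
On the other hand, $f^n$ maps $H_n\cap h(B)$ isomorphically onto the zero divisor of $q$ in $B$, whose mass is at least $cM$ by Lelong's inequality. Summing over the branches $h$, the integral is at least $cMd^{kn}$. Letting $n\to\infty$ we obtain $M\le C\kappa$, which is false for large $\kappa$.
\end{proof}

\section{Parabolic fibrations}\label{S:fib}

Given an invariant fibration $\pi:\PP^k\dto Y$, we regard $\C(Y)$ as a subfield of $\C(\PP^k)$. A hypersurface $E$ is horizontal exactly when $\ord_E$ is trivial on $\C(Y)$. Since $\C(Y)$ is algebraic over $f^*\C(Y)$, the hypersurface $E$ is horizontal if and only if $f(E)$ is.

\subsection{From vector fields to fibrations}

The next proof separates tangent from transverse hypersurfaces and applies a finiteness theorem to the former. This method was used for foliated surfaces by Favre and Pereira~\cite[Propositions~2.1 and~3.5]{FP}.

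\begin{prop}\label{P:fib}
If there is a local system $\cW$ as in Proposition~\ref{P:global}, then $f$ has a parabolic fibration.
\end{prop}

\begin{proof}
The rational functions annihilated by $\cD$ form a proper subfield of $\C(\PP^k)$, which is algebraically closed in $\C(\PP^k)$ and stable under $f^*$. It defines an invariant fibration $\pi:\PP^k\dto Y$ with irreducible general fiber and $\dim Y<k$. It remains to construct the weights.

\smallskip
\noindent{\bf 1.} The bundle $\cD$ extends as a subbundle across the general point of any irreducible hypersurface $E$. Call $E$ \emph{tangent} if $\cD\subset TE$ there. We claim that $E$ is tangent if and only if $f(E)$ is. In suitable coordinates at a general point of $E$ and at its image, $f=(z_1^e,z_2,\dots,z_k)$. If $f(E)$ is tangent, a local frame of $\cD$ lifts to holomorphic vector fields which are tangent to $E$ and independent along $E$. Otherwise $\cD$ has a local section $v$ transverse to $f(E)$, and $z_1^{e-1}f^*v$ is a holomorphic section of $\cD$ transverse to $E$.

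\smallskip
\noindent{\bf 2.} Only finitely many horizontal hypersurfaces are tangent. This follows from the argument of Darboux and Jouanolou~\cite{Jo}, which we recall. Let $D_1,\dots,D_r$ be polynomial vector fields on $\C^k$ spanning $\cD$ generically. If $\{P=0\}$ is irreducible and tangent, then the quotients $D_jP/P$ are polynomials of bounded degree. From infinitely many horizontal tangent hypersurfaces we could therefore build $k+1$ non-zero forms $\eta_i=\sum_l c_{il}\,dP_{il}/P_{il}$ vanishing on $\cD$, where the $c_{il}$ are constants and the hypersurfaces $\{P_{il}=0\}$ are horizontal and pairwise distinct. After renumbering, there is a relation $\eta_0=\sum_{i=1}^t a_i\eta_i$ over $\C(\PP^k)$ with $\eta_1,\dots,\eta_t$ independent. The Lie derivatives of the $\eta_i$ along $D_j$ vanish, so $D_ja_i=0$, that is $a_i\in\C(Y)$. Then the $a_i$ have no horizontal poles, and the right-hand side is regular along each $\{P_{0l}=0\}$. This is a contradiction.

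\smallskip
\noindent{\bf 3.} Call $E$ \emph{exceptional} if the components of the sets $f^{-n}(E)$, $n\ge0$, are finite in number. In that case $f^{-1}$ permutes these components. So $E$ is exceptional if and only if $f(E)$ is, and then $(f^n)^*E=d^nE$ for some $n\ge1$. Each exceptional cycle thus contains a critical component, and there are only finitely many exceptional hypersurfaces. We give the horizontal ones the weight $\infty$. By Steps~1 and~2, they include all the horizontal tangent hypersurfaces.

Now let $E$ be horizontal and not exceptional. Choose $n\ge0$ and a component $E'$ of $f^{-n}(E)$ not contained in $Z$, and set $\nu(E)=e$ where $e=e(f^n,E')$. Near a general point of $E'$ the sections of $\cW$ are holomorphic, and one of them is transverse to $E'$ by Step~1. Push them forward by $f^n$, and let $z_1$ be a local equation of $E$. We find that near a general point of $E$ every multivalued section $v$ of $\cW$ satisfies
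\[
v(z_1)=O\bigl(|z_1|^{1-1/e}\bigr)~,
\]
and that this order is attained by some $v$. Hence $e$ depends only on $\cW$ and $E$. Taking $n=0$ shows that $\nu(E)=1$ when $E\not\subset Z$. Using the same $E'$ for $E$ and for $f(E)$ gives~\eqref{E:nu}.
\end{proof}

\subsection{From fibrations to symmetries}

Suppose now that $\pi:\PP^k\dto Y$ is a parabolic fibration, with $Y$ smooth and projective. Let $Z_0$ be a hypersurface containing all the $E$ with $\nu(E)>1$, and outside which $\pi$ is a holomorphic submersion. If $E\not\subset Z_0$ is vertical, then it dominates a divisor of $Y$ and $\ord_E(\C(Y)^*)=\Z$. For each vertical component $E$ of $Z_0$, choose $h_E\in\C(Y)^*$ with $\ord_E(h_E)\neq0$. Let $Z$ be the union of $Z_0$ with the zeros and poles of these functions. A deck map $\ga$ is \emph{fibered} if $\pi\circ\ga=\pi$.

\begin{lemma}\label{L:extend}
Let $B$ be a ball disjoint from $Z$. Every germ of fibered deck map at a point of $B$, of any level, extends holomorphically to $B$.
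\end{lemma}

\begin{proof}
The graph of the germ lies in an irreducible component of $\{f^n(x)=f^n(y)\}$. Let $\Sigma$ be the normalization of this component. The two projections $p_1,p_2:\Sigma\to\PP^k$ are finite, and $p_1^*=p_2^*$ on $\C(Y)$. It suffices to show that $p_1$ is \'etale over $B$. By purity of the branch locus, we need only consider a prime divisor $\tilde E\subset\Sigma$ with $p_1(\tilde E)\not\subset Z$.

Put $E_i=p_i(\tilde E)$, $a_i=e(p_i,\tilde E)$ and $e_i=e(f^n,E_i)$. Abhyankar's lemma gives
\[
a_1e_1=a_2e_2=\mathrm{lcm}(e_1,e_2)~.
\]
Moreover $a_1\ord_{E_1}=a_2\ord_{E_2}$ on $\C(Y)$. If $E_1$ is horizontal, so is $E_2$, and~\eqref{E:nu} gives $e_1=\nu(f^n(E_1))=e_2\,\nu(E_2)$. If $E_1$ is vertical, so is $E_2$. In that case $E_2\not\subset Z_0$, since otherwise $h_{E_2}$ would have a zero or a pole along $E_1$. Both value groups are then $\Z$, so $a_1=a_2$ and $e_1=e_2$. In either case $e_2$ divides $e_1$, and $a_1=1$.
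\end{proof}

\begin{prop}\label{P:converse}
Let $p\in J\setminus Z$ be a repelling periodic point, with Poincar\'e map $\si$. Then $\si$ has a non-trivial symmetry. If $Y$ is a point, the symmetries act transitively on $\si^{-1}(x)$ for every $x\notin Z$.
\end{prop}

\begin{proof}
The data $\pi$, $\nu$ and $Z$ also serve for the iterates of $f$, so we may assume that $f\circ\si=\si\circ\La$, with $\La$ in normal form. Fix a ball $B$ around $p$ disjoint from $Z$. Since $\pi$ is a submersion at $p$, the map $\bar f$ is holomorphic and locally invertible at $\pi(p)$. Choose a bounded neighborhood $V$ of $0$ with $\La^{-1}(V)\subset V$ and $\si(V)\Subset B$, such that $\si$ is injective on $V$ and $\bar f$ is injective on $\pi(\si(V))$. By Lemma~\ref{L:equi} the deck maps on $B$ are uniformly Lipschitz on compact sets. So there is a ball $V'\subset V$ centered at $0$ such that any deck map on $B$ sending one point of $\si(V')$ into $\si(V')$ sends all of $\si(V')$ into $\si(V)$.

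\smallskip
\noindent{\bf 1.} Let $\ga$ be such a deck map, fibered and of level $n$, and put $g=\si^{-1}\ga\si:V'\to V$. We claim that $g\in\cS$ and that $\La^ng\La^{-n}$ is a symmetry. For $j\ge0$ the germ $\si g_j\si^{-1}$ at $p$ is a deck map of level $n+j$. It is fibered, by the injectivity of $\bar f$, and so it extends to $B$ by Lemma~\ref{L:extend}. These extensions are equicontinuous and $g_j(0)\to0$. Hence for large $j$ the germs $g_j$ extend to maps $V'\to V$, and Lemma~\ref{L:poly} shows that $g\in\cS$. The identity $\si\La^ng=\si\La^n$ holds on $V'$, hence on $\C^k$. This proves the claim.

\smallskip
\noindent{\bf 2.} Let $r=k-\dim Y>0$. The closures of the general fibers of $\pi$ are irreducible of dimension $r$ and all have the same degree. So $f^n$ maps a general one onto another with degree $d^{rn}$. At a general point of $B$ this gives $d^{rn}$ germs of fibered deck maps, and they extend to $B$.

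We can therefore find pairwise distinct fibered deck maps $\ga_j$ on $B$ converging locally uniformly to a map $\ga_\infty$, with $\ga_\infty^*T=T$. The measure $(\ga_\infty^*T)^k=\mu$ is non-zero on $B$ because $p\in J$. Approximating the potential of $T$ uniformly by smooth ones shows that this measure would vanish if $\ga_\infty$ had rank less than $k$ everywhere. So $\ga_\infty$ is locally invertible at some point. Near that point the maps $\ga_{j+1}^{-1}\circ\ga_j$ are non-trivial fibered deck maps tending to the identity. Their extensions to $B$ also tend to the identity, by normality. Step~1 applies to them for large $j$ and gives a non-trivial symmetry.

\smallskip
\noindent{\bf 3.} Suppose $Y$ is a point and $\si(z)=\si(z')=x\notin Z$. By~\eqref{E:nu}, $x$ is not a critical value of any iterate. For large $n$ the points $\La^{-n}z$ and $\La^{-n}z'$ lie in $V'$, and there is a germ of deck map of level $n$ sending $\si(\La^{-n}z)$ to $\si(\La^{-n}z')$. It extends to $B$, and the symmetry given by Step~1 sends $z$ to $z'$.
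\end{proof}

\subsection{Proof of Theorem~A and Corollary~B}

In Theorem~A, condition~(1) implies~(3) by Propositions~\ref{P:local}, \ref{P:global} and~\ref{P:fib}, and (3) implies~(2) by Proposition~\ref{P:converse}. Finally (2) implies~(1) by (P1), since $J$ is not contained in a hypersurface. \qed

\begin{proof}[Proof of Corollary~B]
We use the same reduction as in one variable, see~\cite{BE,JX1}. The maps $A_i$ are contractions. Place the fixed point of $A_1$ at the origin. Then $p=\psi(0)$ is a repelling fixed point of $f^{n_1}$. If $\psi(z)\in J$ then $\psi(A_1^jz)\in J$ for all $j$, so $p\in J$. The formula $\si=f^{jn_1}\circ\psi\circ A_1^j$ extends $\psi$ to a Poincar\'e map at $p$. By analytic continuation, $f^{n_i}\circ\si=\si\circ A_i^{-1}$ on $\C^k$ for $i=1,2$. Hence
\[
\si\circ A_1^{-1}A_2^{-1}=f^{n_1+n_2}\circ\si=\si\circ A_2^{-1}A_1^{-1}~,
\]
and $A_1^{-1}A_2^{-1}A_1A_2$ is a symmetry. It is non-trivial, because commuting contractions have the same fixed point. Theorem~A now applies.
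\end{proof}

\subsection{Proof of Theorem~C}

A parabolic fibration over a point is the same thing as type~(1). Maps of types~(2) and~(3) preserve a pencil of lines, which is parabolic for the weight $\infty$ on $\{z=0\}$, respectively the weight $2$ on $\{z=\pm2\}$. In type~(4) the pencil is tangent to a holomorphic vector field with isolated zeros, so the corresponding foliation has trivial cotangent bundle. By~\cite[Proposition~2.1]{FP} no critical curve is transverse to it, and we may take $\nu\equiv1$.

Conversely, suppose $f$ has a parabolic fibration over a curve. Dabija and Jonsson~\cite{DJ} proved that an invariant pencil with irreducible general member is either a pencil of lines or a pencil as in~(4), see also~\cite[Theorem~C]{FP}. So we may assume that $f=[P(x,y):Q(x,y):R(x,y,z)]$ with $R$ monic in $z$, and that $\pi=x/y$. Set $\Delta=\sum(1-1/\nu(E))\,E$. Equation~\eqref{E:nu} reads
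\[
f^*\Delta-\Delta=\mathrm{div}(\partial R/\partial z)~.
\]
Comparing total degrees, and then degrees in $z$, we find that both degrees of $\Delta$ equal $1$. Thus no component of $\Delta$ passes through $[0:0:1]$, and $\Delta$ is either a line or one half of a reduced conic. In the first case we may assume that $\Delta=\{z=0\}$. Then $R=z^d$, which is type~(2).

In the second case we may write the conic as $\{z^2=4q(x,y)\}$ with $q\neq0$. Then
\[
R^2-4q(P,Q)=(z^2-4q)\,S^2~,\quad\text{where }S=d^{-1}\partial R/\partial z~.
\]
Substitute $z=t+q/t$. The expressions $R\pm(t-q/t)S$ are Laurent polynomials in $t$ over $\C(x,y)$ whose product is the non-zero constant $4q(P,Q)$, so they are monomials. Looking at the leading term and using the symmetry $t\mapsto q/t$, we see that they equal $2t^d$ and $2(q/t)^d$. Hence
\[
R=t^d+(q/t)^d\quad\text{and}\quad q(P,Q)=q^d~.
\]
If $q$ has rank two, take $q=xy$. Then $q(P,Q)/R^2$ is a rational function of $q/z^2$, and $f$ is of type~(4). If $q$ has rank one, take $q=y^2$. Then $Q=\pm y^d$, and in the chart $y=1$ the map $f$ is of type~(3). \qed

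\begin{thebibliography}{99}

\bibitem{BL} F.~Berteloot and J.-J.~Loeb, \emph{Une caract\'erisation g\'eom\'etrique des exemples de Latt\`es de $\PP^k$}, Bull. Soc. Math. France \textbf{129} (2001).

\bibitem{BD} J.-Y.~Briend and J.~Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\C\PP^k$}, Acta Math. \textbf{182} (1999).

\bibitem{BE} X.~Buff and A.~Epstein, \emph{From local to global analytic conjugacies}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem{DJ} M.~Dabija and M.~Jonsson, \emph{Endomorphisms of the plane preserving a pencil of curves}, Internat. J. Math. \textbf{19} (2008).

\bibitem{Di} T.-C.~Dinh, \emph{Sur les applications de Latt\`es de $\PP^k$}, J. Math. Pures Appl. \textbf{80} (2001).

\bibitem{DS1} T.-C.~Dinh and N.~Sibony, \emph{Sur les endomorphismes holomorphes permutables de $\PP^k$}, Math. Ann. \textbf{324} (2002).

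\bibitem{DS2} T.-C.~Dinh and N.~Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, in Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem{DFG} R.~Dujardin, C.~Favre and T.~Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{EvS} A.~Eremenko and S.~van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{FP} C.~Favre and J.~V.~Pereira, \emph{Foliations invariant by rational maps}, Math. Z. \textbf{268} (2011).

\bibitem{GK} M.~Guysinsky and A.~Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. \textbf{5} (1998).

\bibitem{JX1} Z.~Ji and J.~Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi \textbf{11} (2023).

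\bibitem{JX2} Z.~Ji and J.~Xie, \emph{Local rigidity of Julia sets}, preprint, 2023.

\bibitem{Jo} J.-P.~Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{Mi} J.~Milnor, \emph{On Latt\`es maps}, in Dynamics on the Riemann sphere, Eur. Math. Soc., 2006.

\bibitem{Ra} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Ri} J.~F.~Ritt, \emph{Periodic functions with a multiplication theorem}, Trans. Amer. Math. Soc. \textbf{23} (1922).

\bibitem{Ue} T.~Ueda, \emph{Fatou sets in complex dynamics on projective spaces}, J. Math. Soc. Japan \textbf{46} (1994).

\end{thebibliography}

\end{document}
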